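\documentclass[11pt]{article}

\usepackage{amssymb,amsthm,amsmath}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\need}{\mathrm{need}}
\newcommand{\gain}{\mathrm{gain}}
\newcommand{\hv}{\mathrm{heavy}}
\newcommand{\lt}{\mathrm{light}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\epsilon}

\allowdisplaybreaks

\begin{document}

\title{An Efficient Polynomial Time Approximation Scheme For Minimizing Total Weighted Flow-time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the preemptive scheduling of jobs with release times on one machine, with the goal of minimizing the total weighted flow-time. Feige, Kulkarni, and Li gave a polynomial time $O(1)$-approximation and a quasi-polynomial time approximation scheme for this problem. Armbruster, Rohwedder, and Wiese later gave a PTAS, in which the exponent of the running time grows exponentially with $1/\eps$.

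We give an \emph{efficient} PTAS: a deterministic $(1+\eps)$-approximation whose running time is a function of $\eps$ times a fixed polynomial in the input length. Since the problem is strongly NP-hard, it has no fully polynomial scheme unless P${}={}$NP. Our algorithm works for every weighted $\ell_q$-norm of flow-time, and its running time bound is the same for all $q\ge1$. We also show that the problem with arbitrary monotone cost functions is APX-hard, so no approximation scheme extends that far.
\end{abstract}

\section{Introduction}

An instance of the weighted flow-time problem (min-WPFT) is a set $J$ of $n$ jobs. Job $j$ has a release time $r_j$, a size $p_j$, and a weight $w_j$. The jobs run on one machine and may be preempted. If $j$ completes at time $C_j$, then its flow-time is $F_j=C_j-r_j$, and we wish to minimize $\sum_j w_jF_j$. Two generalizations are well studied. The first asks to minimize the weighted $\ell_q$-norm $(\sum_j w_jF_j^q)^{1/q}$. The second is the \emph{general scheduling problem} (GSP) of Bansal and Pruhs \cite{BP14}, which asks to minimize $\sum_j f_j(F_j)$ for arbitrary nondecreasing functions $f_j$.

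To discuss earlier results, let $N$ be the length of the input in binary, and let $\hat P$ be the ratio of the largest size to the smallest. We write $O_\eps(\cdot)$ to hide a factor that depends only on $\eps$. An exponent written $O(1)$ is always an absolute constant. An approximation scheme is \emph{efficient} (an EPTAS) if it runs in time $O_\eps(N^{O(1)})$.

Chekuri and Khanna \cite{CK02} approximated min-WPFT within $1+\eps$ in quasi-polynomial time when $\hat P$ is polynomially bounded. Batra, Garg, and Kumar \cite{BGK18} found an $O(1)$-approximation in pseudo-polynomial time. Feige, Kulkarni, and Li \cite{FKL19} removed the dependence on $\hat P$ from both results. They obtained a polynomial time $O(1)$-approximation, and a $(1+\eps)$-approximation in time $n^{O(\eps^{-5}\log^2n)}$. Rohwedder and Wiese \cite{RW21} lowered the constant to $2+\eps$, and Armbruster, Rohwedder, and Wiese \cite{ARW23} then gave a PTAS. The table of their dynamic program is indexed by up to $(2/\eps)^{2/\eps}$ numbers of pseudo-polynomial magnitude, so this quantity enters the exponent of the running time. Wiese \cite{W18} gave a fixed-parameter scheme whose parameters include the largest size and the largest weight.

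For $\ell_q$-norms with $q>1$, the best polynomial time ratios that we know of are those of \cite{ARW24}: at most $6+\eps$, and tending to $2+\eps$ as $q$ grows. That paper also gives a constant ratio for each fixed $q<1$, and a quasi-polynomial time scheme for quasi-polynomially bounded inputs. Our main result improves on all these single machine results.

\begin{thm}\label{thm:final}
For every $\eps>0$ there is a deterministic $(1+\eps)$-approximation algorithm with running time $O_\eps(N^{O(1)})$ for each of the following objectives on a single machine:
\begin{itemize}
\item the total weighted flow-time, and
\item the weighted $\ell_q$-norm of flow-time, where the rational number $q\ge1$ is part of the input.
\end{itemize}
The same holds for every fixed rational $q\in(0,1)$, with a hidden factor that also depends on $q$.
\end{thm}

The problem min-WPFT is strongly NP-hard \cite{LLLR84}, so the hidden factor cannot be polynomial in $1/\eps$ unless P${}={}$NP. Ours is a tower of exponentials of constant height, and we have not tried to optimize it.

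It is natural to ask for the same result for GSP. Here the best known polynomial time ratio is $O(\log\log\hat P)$ \cite{BP14}. Armbruster, Rohwedder, and Wiese \cite{ARW25} gave a quasi-polynomial time $(2+\eps)$-approximation for quasi-polynomially bounded sizes. They list as open whether GSP has a constant factor approximation, or even a PTAS. We rule out the second possibility, and leave the first open.

\begin{thm}\label{thm:hard}
GSP with sizes encoded in binary is APX-hard, even if all cost functions take values in $\{0,1,\infty\}$.
\end{thm}

\subsection{Our Techniques}

As in \cite{BGK18,RW21}, we divide time by a hierarchical grid, and as in \cite{RW21} we shift it at random. We take two ideas from the $(6+\eps)$-approximation of \cite{ARW24}. Jobs released long before a grid cell affect it only through one number, the time at which they leave the machine free. Moreover, the dynamic program can be indexed by cost rather than by this number. We arrange the grid so that these ideas lose only a factor of $1+\eps$.

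At a cell with $K$ children, the dynamic program has to solve a problem with $K$ families of prefix constraints, which we call \emph{Staircase Cover}. For $K=1$ this is the classical problem of Lawler and Moore \cite{LM69}. The direct extension of their algorithm keeps $K$ exact numbers, which puts $K$ in the exponent. These numbers cannot be rounded in the usual way, since the machine has no spare capacity.

The main new ingredient is an exchange lemma (Lemma~\ref{lem:exchange}). It says that if we tighten one family of constraints in certain ways, then \emph{every} solution can be repaired at the price of the increase in the \emph{optimum}, plus one item. Hence we may round each of the $K$ numbers according to the cost of attaining it. This leaves polylogarithmically many values for each number, whatever the job sizes are, and $(\log N)^{K}$ is bounded by a function of $K$ times $N$.

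The extra item is affordable only if it can be charged to many items of similar cost, or to a much more expensive one. We therefore sort the items into bands by cost. Where the optimum uses few items of the highest band, a second application of the exchange lemma finds replacements for them with a polylogarithmic number of guesses. We do not use the reduction of \cite{FKL19}, and this is why the algorithm extends to all $\ell_q$-norms.

For Theorem~\ref{thm:hard} we embed a covering problem on a tree into GSP. The tree is an adaptation of the one that Chakrabarty, Grant, and K\"onemann \cite{CGK10} used to prove that priority tree cover is APX-hard.

\section{Preliminaries}\label{sec:prelim}

Release times are nonnegative integers, and sizes and weights are positive integers. We assume that $1/\eps$ is an integer, at least $2$. It suffices to prove ratios of $1+O(\eps)$.

\paragraph{Optimality of EDF} For a set $A$ of jobs, let $p(A)$ be its total size. Let $\beta(A,b)$ be the earliest time by which a machine that is available from time $b$ can complete $A$. Processing the jobs in order of release attains this time, so
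\begin{equation}\label{eq:beta}
\beta(A,b)=\max\Big\{b+p(A),\ \max_{j\in A}\big(r_j+p(\{i\in A:r_i\ge r_j\})\big)\Big\}.
\end{equation}
If no job of $A$ is released later than a job of a disjoint set $A'$, then
\begin{equation}\label{eq:compose}
\beta(A\cup A',b)=\beta(A',\beta(A,b)).
\end{equation}

\begin{thm}[\cite{H74}, see also \cite{BP14}]\label{thm:edf}
Integer deadlines $d_j>r_j$ can be met if and only if, for all $s<t$, the jobs with $s\le r_j$ and $d_j\le t$ have total size at most $t-s$. In this case Earliest Deadline First (EDF) meets them.
\end{thm}

Equivalently, we need $\beta(\{j:d_j\le t\},0)\le t$ for all integers $t\ge0$. Let $T$ be the least power of two that is at least $\max_jr_j+p(J)$. Running EDF on the completion times of a schedule delays no job. So it is enough to compare with schedules whose completion times are integers not exceeding $T$.

\paragraph{Rounding} For $\eta\in(0,1]$, the \emph{$\eta$-rounding} of an integer $x\ge0$ is the least element $\hat x\ge x$ of the set $\{0\}\cup\{\lfloor(1+\eta)^i\rfloor:i\ge0\}$. We have $\hat x\le(1+\eta)x$, and the integers up to $Z\ge2$ have $O(\eta^{-1}\log Z)$ different roundings. We shall also use that
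\begin{equation}\label{eq:polylog}
(\ln x)^k\le k!\,x\qquad\text{for all }x\ge1\text{ and all integers }k\ge0.
\end{equation}

\paragraph{Notations} We write $[m]=\{1,\dots,m\}$ and $\log=\log_2$. Vectors are compared coordinate by coordinate. To \emph{guess} a value means to try all possibilities.

\section{Our Algorithm}\label{sec:alg}

We prove a statement about a wider class of cost functions.

\begin{thm}\label{thm:general}
Suppose that each job has a cost function $f_j:[1,\infty)\to[1,\infty)$ such that $f_j(x)/x^\eps$ is nondecreasing. Suppose that at integers with $O_\eps(N)$ bits, $f_j$ can be evaluated up to an additive error of $2^{-k}$ in time $O_\eps((N+k)^{O(1)})$. Let $\opt_\eps$ be the minimum of $\sum_jf_j((1+\eps)F_j)$ over all schedules. Then in time $O_\eps(N^{O(1)})$ we can find a schedule with $\sum_jf_j(F_j)\le(1+O(\eps))\,\opt_\eps$.
\end{thm}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:final}}]
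Take $f_j(x)=w_jx^q$. For $1\le q\le N/\eps$, Theorem~\ref{thm:general} applies and approximates the norm within $(1+O(\eps))^{1/q}(1+\eps)=1+O(\eps)$. For $q<1$ we run it with accuracy at most $\eps q$. For $q>N/\eps$ the norm lies between $\max_jF_j$ and $2^\eps\max_jF_j$, because $\sum_jw_j\le2^N$. In this case we process the jobs in order of release, which minimizes $\max_jF_j$.
\end{proof}

The algorithm for Theorem~\ref{thm:general} repeatedly solves the following problem, \emph{Staircase Cover}. There are items $1,\dots,n$ with positive integer sizes $p_j$. For each $i\in[K]$ there are demands $D_i(m)\in\Z\cup\{-\infty\}$, $m\in[n]$, and prices $c_{ij}\in[Z]\cup\{\infty\}$, $j\in[n]$. A solution is a tuple $X=(X_1,\dots,X_K)$ of sets of items, not necessarily disjoint, with $c_{ij}<\infty$ for $j\in X_i$. It is \emph{feasible} if
\[
p(X_i\cap[m])\ge D_i(m)\qquad\text{for all }i\in[K],\ m\in[n].
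\]
Each item of $\bigcup_iX_i$ is paid for once, at the highest price at which it is used:
\[
c(X)=\sum_{j\in\bigcup_iX_i}\max\{c_{ij}:j\in X_i\}.
\]
The key result is the following.

\begin{thm}\label{thm:stair}
Given a feasible instance of Staircase Cover of length $N'$, we can find a feasible solution of cost at most $1+\eps$ times the optimum in time $O_{K,\eps}((N'+Z)^{O(1)})$.
\end{thm}

Feasibility is easy to test, by putting every item of finite price into each $X_i$. We prove Theorem~\ref{thm:stair} in Section~\ref{sec:stair} and assume it until then. In Section~\ref{sec:reduction} we reduce the scheduling problem to a selection problem on a tree, and in Section~\ref{sec:dp} we solve that problem.

\subsection{Reduction to a Selection Problem}\label{sec:reduction}

Let $L=9/\eps^3$, $K=2^L$, and $\kappa=1+1/\eps$. Let $P$ be the least odd integer with $P\ge\max\{1,\log T\}$. We guess $\sigma\in[L]$ and $\xi\in\{0,\dots,P-1\}$, and add $\lfloor\xi T/P\rfloor$ to all release times. This does not change the problem, and all completion times of interest are now below $2T$.

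Put $\lambda_0=1$ and $\lambda_\ell=2^{\sigma+(\ell-1)L}$ for $\ell\ge1$. Let $\lambda^*$ be the first of these numbers that is at least $2T$. A \emph{cell} is an interval of integers $[a,a+\lambda_\ell)\subseteq[0,\lambda^*)$ in which $a$ is a multiple of $\lambda_\ell$. The cells form a tree with root $[0,\lambda^*)$, and each cell has at most $K$ children.

A job $j$ is \emph{old} for a leaf $\{t\}$ if $r_j\le t$. It is old for an inner cell $[a,a+\lambda)$ if $r_j<a-\lambda/\eps$. No job is old for the root, and a job that is old for a cell is old for its children. A cell is a \emph{segment} of $j$ if $j$ is old for the cell but not for its parent. Let $J(I)$ be the set of jobs that have the cell $I$ as a segment. The following facts are immediate.

\begin{itemize}
\item The segments of $j$ partition $[r_j,\lambda^*)$.
\item If $I'$ is a strict descendant of $I$, then the jobs of $J(I)$ are released before those of $J(I')$.
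\item Call the segments of $j$ that have a common parent $I=[a,a+\lambda)$ a \emph{group}. Their union is an interval that ends where $I$ ends. Such a group exists only if $r_j\in[a-\lambda/\eps,a+\lambda)$.
\item Call an inner cell $[a,a+\lambda)$ \emph{active} if some release time lies in $[a-\lambda/\eps,a+\lambda)$. There are at most $\kappa n$ active cells of each length. No strict descendant of an inactive cell is a segment.
\end{itemize}

A \emph{selection} chooses, for each job, some of its segments. Choosing the segment $[a,e)$ of $j$ means that $j$ may be unfinished during it, and this has \emph{price} $f_j(e-r_j)$. Each group pays the highest price of a chosen segment in it, and the \emph{cost} of the selection is the sum over all groups. Let $U_t$ be the set of jobs with $r_j\le t$ whose segment containing $t$ is not chosen. The selection is \emph{feasible} if $\beta(U_t,0)\le t$ for every $t\in[0,\lambda^*)$.

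\begin{lemma}\label{lem:toschedule}
A feasible selection of cost $z$ gives a schedule with $\sum_jf_j(F_j)\le z$.
\end{lemma}
\begin{proof}
The segment $\{r_j\}$ of $j$ is chosen, since otherwise $\beta(U_{r_j},0)>r_j$. Let $d_j$ be the end of the last chosen segment of $j$. Then $\sum_jf_j(d_j-r_j)\le z$. For $t<\lambda^*$ we have $\{j:d_j\le t\}\subseteq U_t$, and moreover $\beta(J,0)\le\lambda^*$. So EDF meets all deadlines by Theorem~\ref{thm:edf}.
\end{proof}

\begin{lemma}\label{lem:toselection}
For some $\sigma$ and $\xi$ there is a feasible selection of cost at most $(1+\eps)\opt_\eps$.
\end{lemma}
\begin{proof}
Take a schedule that attains $\opt_\eps$, and choose the segments of $j$ that meet $[r_j,C_j)$. All jobs of $U_t$ are complete by time $t$, so this selection is feasible. We bound its expected cost when $\sigma$ and $\xi$ are uniform and independent. Fix a job $j$ and write $F=F_j$.

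Let $[a,a+\lambda)$ be the segment that contains $C_j-1$. Either $\lambda=1$ and it ends at $C_j$, or $\lambda<\eps(a-r_j)\le\eps F$. Hence its group pays at most $f_j((1+\eps)F)$.

Any other group that pays something belongs to a cell of some length $\lambda\in[2,T]$ whose end $e$ satisfies $r_j<e<C_j$ and $e-r_j\le\kappa\lambda$. This group pays
\[
f_j(e-r_j)\le f_j(F)\cdot\big((e-r_j)/F\big)^\eps .
\]
Fix a power of two $\lambda\in[2,T]$. It is a cell length with probability $1/L$. We condition on this event and bound the total payment of these groups, in units of $f_j(F)$.

If $\lambda\le F/\kappa$, there are at most $\kappa$ such groups, and each pays at most $(\kappa\lambda/F)^\eps$. The sum over all these $\lambda$ is at most $\kappa/(1-2^{-\eps})\le2\kappa/\eps$.

If $\lambda>F/\kappa$, the payment is at most the number of multiples of $\lambda$ in $(r_j,C_j)$. Since $P$ is odd and $T/\lambda$ is a power of two, $\xi T/P\bmod\lambda$ is uniform over the multiples of $\lambda/P$ in $[0,\lambda)$. An integer time $x$ is shifted to a multiple of $\lambda$ exactly when $\xi T/P\in[-x,-x+1)$ modulo $\lambda$. An interval of length $F$ contains at most $FP/\lambda+1$ multiples of $\lambda/P$, so the expected number is at most $F/\lambda+1/P$. The sum over all these $\lambda$ is at most $2\kappa+1$.

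Altogether the other groups of $j$ pay at most $(2\kappa/\eps+2\kappa+1)f_j(F)/L\le\eps f_j(F)$ in expectation. Summing over the jobs proves the lemma.
\end{proof}

\subsection{Computing a Selection}\label{sec:dp}

\begin{lemma}\label{lem:dp}
Suppose that the prices are replaced by arbitrary values in $[Z]\cup\{\infty\}$, where $Z\ge2$, and that the cheapest feasible selection costs $z^*\le Z$. Then we can find a feasible selection of cost $(1+O(\eps))z^*$ in time $O_\eps((N+Z)^{O(1)})$.
\end{lemma}
\begin{proof}
A selection \emph{below} a cell $I$ is one that chooses only strict descendants of $I$. For $t\in I$, let $U_t^I$ be the set of jobs whose segment containing $t$ is a strict descendant of $I$ and is not chosen. The selection \emph{tolerates} an integer $b\ge0$ if $\beta(U_t^I,b)\le t$ for all $t\in I$. It then tolerates all smaller values as well. The feasible selections are those below the root that tolerate $0$.

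Below a leaf or an inactive cell $[a,e)$ there is only the empty selection, and it tolerates exactly the values $b\le a$. Let $I$ be active, with children $I_1,I_2,\dots$. A selection below $I$ consists of sets $X_i\subseteq J(I_i)$ of jobs that choose $I_i$, and of a selection below each $I_i$. By \eqref{eq:compose}, it tolerates $b$ if and only if for every $i$ the selection below $I_i$ tolerates $\beta(J(I_i)\setminus X_i,b)$.

Number the jobs by nonincreasing release time. By \eqref{eq:beta}, for any number $b_i$ the inequality $\beta(J(I_i)\setminus X_i,b)\le b_i$ is equivalent to
\begin{equation}\label{eq:local}
\begin{aligned}
p(X_i)&\ge p(J(I_i))-(b_i-b),\\
p(X_i\cap[m])&\ge p(J(I_i)\cap[m])-\max\{0,b_i-r_m\}\qquad\text{for all }m\in[n].
\end{aligned}
\end{equation}
So, given $b$ and the $b_i$, finding the cheapest sets $X_i$ is an instance of Staircase Cover. In it, $c_{ij}$ is the price of the segment $I_i$ of $j$, or $\infty$ if $j\notin J(I_i)$.

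Let $\delta=\eps/(3\lceil\log Z\rceil)$. Define $\psi(0)=0$ and $\psi(z)=(1+\eps)(1+\delta)^{\lfloor\log_{3/2}z\rfloor}z$ for $z\in[Z]$. Then $\psi(z)\le(1+O(\eps))z$. We fill a table from the bottom up. The entry $(I,z)$ is either empty, or holds a selection below $I$ of cost at most $\psi(z)$ together with a value $b$ that it tolerates. We maintain the following invariant: if some selection below $I$ of cost at most $z$ tolerates $b^*$, then the entry is not empty and $b\ge b^*$. Entries of leaves and inactive cells are given by the formula above and need not be stored.

Let $I$ be active, and consider such a selection. Let $z_0$ be the payment of its groups with parent $I$, and let $z_i$ be its cost below $I_i$. We guess $z_0$, an index $i^*\ge1$ that maximizes $z_i$, and $y_{i^*}=z_{i^*}$. For every other child we guess only the $\delta$-rounding $y_i$ of $z_i$. We take the selections and the values $b_i$ from the entries $(I_i,y_i)$.

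For the right guesses, the invariant shows that \eqref{eq:local} has a solution of cost at most $z_0$ for every $b\le b^*$. Thus the algorithm of Theorem~\ref{thm:stair} returns a solution of cost at most $(1+\eps)z_0$ for every $b\le b^*$. Binary search in $[0,\lambda^*]$ therefore finds some $b\ge b^*$ for which it does so. The combined selection tolerates this $b$.

For $i\ne i^*$ we have $z_i\le z/2$, hence $y_i\le2z/3$, and hence $\psi(y_i)\le z_i\psi(z)/z$. (If $z=0$, all costs are zero.) Also $\psi(y_{i^*})\le z_{i^*}\psi(z)/z$ and $(1+\eps)z_0\le z_0\psi(z)/z$. So the combined selection costs at most $\psi(z)$. Among all guesses that give cost at most $\psi(z)$, we store one with the largest $b$. This maintains the invariant.

We output the cheapest selection stored at the root. There are $O_\eps(N^2Z)$ entries. Each takes at most $K(Z+1)^2\cdot O(\eps^{-1}\log^2Z)^K$ guesses, which is $O_\eps(Z^3)$ by \eqref{eq:polylog}.
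\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:general}}]
Let $\sigma$ and $\xi$ be as in Lemma~\ref{lem:toselection}, and let $V^*\ge1$ be the cost of the selection given there. Let $\nu=O_\eps(N^2)$ be the number of groups. Guess a power of two $V$ with $V/2<V^*\le V$. There are $O_\eps(N^{O(1)})$ candidates, since the prices can be evaluated in that time.

Put $u=\eps V/\nu$ and $Z=3\nu/\eps$. Replace each price $c$ by an integer in $[c/u,c/u+2]$, or by $\infty$ if that integer exceeds $Z$. The selection of Lemma~\ref{lem:toselection} now costs at most $V^*/u+2\nu$. This is at most $Z$, and also at most $(1+4\eps)V^*/u$. Lemma~\ref{lem:dp} thus finds a feasible selection whose new cost, multiplied by $u$, is $(1+O(\eps))V^*$. This product bounds its true cost. We keep the selection with the smallest product over all guesses, and apply Lemma~\ref{lem:toschedule}.
\end{proof}

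\section{An EPTAS for Staircase Cover}\label{sec:stair}

This section proves Theorem~\ref{thm:stair}. Jobs play no role in it, and $w_j$ will denote a weight that we assign to item $j$.

\paragraph{Weights} Sort the finite prices of an item, and cut the list wherever a price exceeds the previous one by a factor of more than $1/\eps$. Replace the item by consecutive copies, one for each part of the list. Each copy keeps the prices in its part and has price $\infty$ otherwise. The demands at the item move to its last copy, and the demands at the other copies are $-\infty$. The feasible solutions of the two instances correspond to each other. Their costs do not decrease, and grow by a factor of at most $1+\eps+\eps^2+\dots\le1+2\eps$.

So we may assume that item $j$ has a \emph{weight} $w_j\in[Z]$ such that all its finite prices lie in $[w_j,\Gamma w_j]$, where $\Gamma=\eps^{-K}$. Let $w(X)$ be the total weight of the items used by $X$. Note that $w(X)\le c(X)$.

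\paragraph{Bands} We use the following constants, which depend only on $K$ and $\eps$:
\[
A=K\Gamma,\quad\Delta=13A,\quad\Lambda=16A,\quad R=2^{4\Lambda/\eps},\quad M=\Delta R,\quad M'=5K(M+1).
\]
Guess an offset $\sigma\in\{0,\dots,\log R-1\}$, and let $\omega_a=2^{-\sigma}R^{a-1}$ for $a\ge0$. \emph{Band} $a$ consists of the items with $\omega_a\le w_j<\omega_{a+1}$, and for such an item we write $\omega(j)=\omega_a$. Band $0$ is empty, and so is every band above $a^*=\lceil\log Z\rceil+2$. We shall charge our losses to the second term of
\[
\Phi(X)=c(X)+\Lambda\sum_{j\text{ used by }X}\omega(j).
\]
Let $X^*$ be an optimal solution. For a uniformly random $\sigma$, the integer $\lfloor\log w_j\rfloor-\log\omega(j)$ is uniform in $\{0,\dots,\log R-1\}$. So the expectation of $\omega(j)$ is at most $2w_j/\log R=\eps w_j/(2\Lambda)$. We may therefore assume that
\begin{equation}\label{eq:offset}
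2\Lambda\sum_{j\text{ used by }X^*}\omega(j)\le\eps\,c(X^*).
\end{equation}
Since $\Lambda\le R$, the effect of enlarging one of the sets $X_i$ is bounded as follows.
\begin{itemize}
\item[(i)] Adding a set of weight $y$ raises each of $c$ and $\Phi$ by at most $(\Gamma+\Lambda)y$.
\item[(ii)] Adding one item of band at most $a$ raises each by at most $\Gamma\omega_{a+1}+\Lambda\omega_a\le2\Gamma\omega_{a+1}$.
\end{itemize}

\paragraph{Precision} Assume $n\ge2$. For a parameter $\eta$, let
\[
d=\lceil\log n\rceil,\qquad\theta=\big(1+2K(\Gamma+\Lambda)\eta\big)^{M'},\qquad\rho=\theta^{d+4}.
\]
We choose $\eta\le1/R$ such that $\rho^{a^*}\le1+\eps$. This is possible with $1/\eta=O_{K,\eps}(\log^2(nZ))$. From now on $\hat x$ is the $\eta$-rounding of $x$. Let $G$ be the set of roundings of the integers up to $KnZ$, and let $g=\max\{|G|,d+1\}=O_{K,\eps}(\log^3(nZ))$. A number is \emph{small} if it is at most $g^{O_{K,\eps}(1)}$. By \eqref{eq:polylog}, small numbers are $O_{K,\eps}(nZ)$.

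\paragraph{Partial solutions} A \emph{block} is a set $B$ of consecutive items, possibly empty. An \emph{$a$-solution on $B$} is a solution, not necessarily feasible, that uses only items of $B$ from bands at most $a$. For such an $X$, let $\gain_i(X)=p(X_i)$, and let $\need_i(X)$ be the least integer $H\ge0$ such that
\[
H+p(X_i\cap[m])\ge D_i(m)\qquad\text{for all }m\in B.
\]
So $\need_i(X)$ is the amount that earlier items must supply. A solution on $[n]$ is feasible exactly when $\need(X)=0$. We say that $X'$ \emph{dominates} $X$ if $\need(X')\le\need(X)$ and $\gain(X')\ge\gain(X)$.

If $X$ and $Y$ are solutions on a block and on the next block, then their union has gain $\gain(X)+\gain(Y)$ and need $\max\{\need(X),\need(Y)-\gain(X)\}$. Hence domination is preserved under such unions. The functions $c$ and $\Phi$ are additive under them.

\subsection{An Exchange Lemma}

We first consider a single family of constraints. Fix a block $B$ and a set $E\subseteq B$. A set $Y\subseteq E$ \emph{meets} a function $D:B\to\Z\cup\{-\infty\}$ if $p(Y\cap[m])\ge D(m)$ for all $m\in B$. Let $\opt(D)$ be the least weight of such a set, or $\infty$ if there is none. The method of Lawler and Moore \cite{LM69} finds an optimal set in time $(N'+Z)^{O(1)}$. For each $m$ and each $y\le nZ$, it stores the largest size of a subset of $E\cap[m]$ that has weight at most $y$ and satisfies the demands up to $m$.

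\begin{lemma}\label{lem:exchange}
Let $X\subseteq E$ meet $D$, and let $\opt(D')<\infty$. Suppose that either
\begin{itemize}
\item[(a)] $D'=D+\delta$ for a constant $\delta\ge0$, or
\item[(b)] for some $m_0$, we have $D(m)=D'(m)$ for $m\le m_0$ and $D(m)=-\infty$ for $m>m_0$.
\end{itemize}
Then we can efficiently make $X$ meet $D'$ by adding a subset of $E$ of weight at most $\opt(D')-\opt(D)$, and at most one further item of $E$.
\end{lemma}
\begin{proof}
Let $Y$ be optimal for $D'$. We find $Y'\subseteq Y$ such that $Y\setminus Y'$ meets $D$, and such that $X\cup Y'$ together with at most one more item $y\in Y$ meets $D'$. The first property gives $w(Y')\le\opt(D')-\opt(D)$.

(a) Let $Y'$ be the longest prefix of $Y\setminus X$ of size at most $\delta$, and let $y$ be the next item of $Y\setminus X$. Removing $Y'$ from $Y$ loses at most $\delta$, so $Y\setminus Y'$ meets $D$. If $y$ does not exist, then $X\cup Y'\supseteq Y$. Otherwise, for $m<y$ the set $X\cup Y'$ contains $Y\cap[m]$. For $m\ge y$, the added items lie in $[m]$ and have size more than $\delta$. In both cases the demand $D'(m)$ is satisfied.

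(b) Let $\delta=p(Y\cap[m_0])-p(X\cap[m_0])$. If $\delta\le0$, take $Y'=Y\setminus[m_0]$, and both properties are clear. Otherwise, take the shortest suffix of $(Y\setminus X)\cap[m_0]$ of size at least $\delta$. Let $y$ be its first item and $Y''$ the rest, so that $p(Y'')<\delta$. Put $Y'=Y''\cup(Y\setminus[m_0])$.

The set $X\cup Y'\cup\{y\}$ satisfies the demands up to $m_0$ because $X$ does. Its part in $[m_0]$ has size at least $p(Y\cap[m_0])$, and it contains all later items of $Y$. So it satisfies the later demands of $D'$ as well.

The set $W=Y\setminus Y'$ agrees with $Y$ up to $y$, so it remains to consider $y<m\le m_0$. We have $W\subseteq[m_0]$ and $p(W)\ge p(X\cap[m_0])$. Every item of $W$ after $y$ belongs to $X$. Therefore
\[
p(W\cap[m])\ge p(X\cap[m_0])-p(X\cap(m,m_0])=p(X\cap[m])\ge D(m).\qedhere
\]
\end{proof}

\subsection{Rounding a Partial Solution}

\begin{lemma}\label{lem:round}
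For every nonempty block $B$ and every $a$, we can compute a set of at most $g^{2K}$ \emph{canonical} pairs $(H,U)\in\Z^K\times\Z^K$ with the following property. Given an $a$-solution $X$ on $B$, we can find a canonical pair $(H,U)$ and an $a$-solution $X^+$ on $B$ with
\[
\need(X^+)\le H\le\need(X)\qquad\text{and}\qquad\gain(X^+)\ge U\ge\gain(X).
\]
It is obtained from $X$ by adding $2K$ sets, each of weight at most $\eta\,w(X)$, and at most $2K$ single items.
\end{lemma}
\begin{proof}
Fix $i$, and let $E$ consist of the items $j\in B$ of band at most $a$ with $c_{ij}<\infty$. For $y\in G$, let $H_i(y)$ be the least integer $h\ge0$ with $\opt(D_i-h)\le y$. Let $U_i(y)$ be the largest size of a subset of $E$ of weight at most $y$. Both can be computed by binary search. A pair is canonical if each of its $2K$ coordinates has this form.

Let $y=\opt(D_i-\need_i(X))\le w(X)$, and put $H_i=H_i(\hat y)$. Then $H_i\le\need_i(X)$ and $\opt(D_i-H_i)\le\hat y\le y+\eta\,w(X)$. Lemma~\ref{lem:exchange}(a) makes $X_i$ meet $D_i-H_i$ by adding weight at most $\eta\,w(X)$ and one more item.

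Next, let $D$ equal $\gain_i(X)$ at the last item of $B$ and $-\infty$ elsewhere. Let $y'=\opt(D)\le w(X)$, and put $U_i=U_i(\hat y')\ge\gain_i(X)$. In the same way, Lemma~\ref{lem:exchange}(a) raises the size of $X_i$ to at least $U_i$. We make both additions for every $i$.
\end{proof}

By (i) and (ii), we have
\begin{equation}\label{eq:plus}
c(X^+)\le\theta\,c(X)+4A\omega_{a+1}\qquad\text{and}\qquad\Phi(X^+)\le\theta\,\Phi(X)+4A\omega_{a+1}.
\end{equation}
To \emph{prune} a family of $a$-solutions on $B$, we replace every member $X$ by $X^+$, and keep only the cheapest one for each canonical pair. At most $g^{2K}$ solutions remain. Every original member $X$ is dominated by a remaining one of cost at most $\theta\,c(X)+4A\omega_{a+1}$.

\subsection{Guessing the Heavy Items}

Fix $a\ge1$. Items of band $a$ are \emph{heavy}, and items of lower bands are \emph{light}. An $a$-solution $X$ splits into a heavy part $X_\hv$ and a light part $X_\lt$. When $X$ has few heavy items, rounding it may cost too much. The next lemma finds substitutes for these items while adding only light ones.

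\begin{lemma}\label{lem:guess}
Given a block $B$ and a vector $H\in\Z_{\ge0}^K$, we can list a small number of solutions on $B$, each using at most $M'$ items, all of them heavy, so that the following holds. Let $X$ be an $a$-solution on $B$ with $\need(X)\le H$ and with $k\le M'$ heavy items. Then there is an $a$-solution $X'$ on $B$ with $k$ heavy items such that $X'_\hv$ is on the list, $\need(X')\le H$, $\gain(X')\ge\gain(X)$, and
\[
c(X'_\hv)\le(1+\eta)\,c(X_\hv),\qquad\Phi(X'_\lt)\le\theta\big(\Phi(X_\lt)+2Ak\omega_a\big).
\]
\end{lemma}
\begin{proof}
We modify $X$ in $k$ rounds, keeping $\need(X)\le H$ and never lowering $\gain(X)$. Each round \emph{fixes} one heavy item together with the sets that contain it. Let $W=(W_1,\dots,W_K)$ be the part fixed so far. The algorithm knows $W$, but not the rest of $X$.

For $i\in[K]$ and a position $m$, let $\alpha_i(m)$ be the least weight of a set of light items $j\in B$ with $c_{ij}<\infty$ that satisfies the residual demands
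\[
D_i(m')-H_i-p(W_i\cap[m'])\qquad\text{for all }m'\in B\text{ with }m'\le m.
\]
The function $\alpha=\sum_i\alpha_i$ is nondecreasing, and the algorithm can compute it.

Let $h$ be the first heavy item of $X$ that is not fixed. The light part of $X$ satisfies the residual demands up to $h-1$, so $y:=\alpha(h-1)\le Kw(X_\lt)$. Guess $\hat y$, and let $m^*$ be the largest position, not beyond the end of $B$, with $\alpha(m^*)\le\hat y$. Then $m^*\ge h-1$. Apply Lemma~\ref{lem:exchange}(b) with $m_0=h-1$ for each $i$. This makes the light part satisfy the residual demands up to $m^*$. It adds light sets of total weight at most $\hat y-y\le K\eta\,w(X_\lt)$, and at most $K$ single light items.

Now guess $S=\{i:h\in X_i\}$ and the rounding $\gamma$ of $\max_{i\in S}c_{ih}$. A \emph{candidate} is a heavy item $j\in B$ with $j\le m^*+1$ and $c_{ij}\le\gamma$ for all $i\in S$. The item $h$ is a candidate. Consider the $M'$ candidates of largest size, breaking ties by index (or all candidates, if there are fewer). If $h$ is among them, let $h'=h$. Otherwise all of them have size at least $p_h$, and one of them is not used by $X$, because $X$ has at most $M'-1$ other heavy items. Let $h'$ be this item. Guess $h'$, put it in place of $h$ in the sets $X_i$ with $i\in S$, and fix it.

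The demands up to $m^*$ are satisfied without $h$ or $h'$. Every longer prefix contains both positions, and $p_{h'}\ge p_h$. So we still have $\need(X)\le H$, and the gain has not dropped. The item $h'$ costs at most $1+\eta$ times as much as $h$. By (i) and (ii), the round raises $\Phi(X_\lt)$ by at most $K(\Gamma+\Lambda)\eta\,\Phi(X_\lt)+2A\omega_a$. Over $k\le M'$ rounds this gives the stated bounds.

The list consists of all $W$ that arise from at most $M'$ rounds of guesses. A round has at most $g^22^KM'$ guesses, so the length of the list is small.
\end{proof}

\subsection{Constructing the Solution}

We compute, by induction on $a$, a family $\cF_a(B)$ of at most $g^{2K+1}$ $a$-solutions on each block $B$, with the following property.
\begin{equation}\label{eq:inv}
\begin{gathered}
\text{Every $a$-solution $X$ on $B$ is dominated by a member of $\cF_a(B)$}\\
\text{of cost at most }\rho^a\big(\Phi(X)+\Delta\omega_{a+1}\big).
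\end{gathered}
\end{equation}
If $a=0$ or $B$ is empty, the family consists of the empty solution. Let $a\ge1$, and suppose that all families $\cF_{a-1}(\cdot)$ are known.

\begin{lemma}\label{lem:few}
Given $B$ and $H\in\Z_{\ge0}^K$, we can compute a family $\cC_a(B,H)$ of $a$-solutions on $B$, of small size, with the following property. For every $a$-solution $X$ on $B$ with $\need(X)\le H$ and $k\le M'$ heavy items, the family has a member $X''$ with $\need(X'')\le H$, $\gain(X'')\ge\gain(X)$, and
\[
c(X'')\le\theta\rho^{a-1}\big(\Phi(X)-k\omega_a+\Delta\omega_a\big).
\]
\end{lemma}
\begin{proof}
Take a solution $W$ from the list of Lemma~\ref{lem:guess}. Its items cut the rest of $B$ into at most $M'+1$ blocks. On each such block $B'$ choose a member of $\cF_{a-1}(B')$, and form the union with $W$. The family consists of all these unions, so its size is small.

Given $X$, let $X'$ be as in Lemma~\ref{lem:guess} and take $W=X'_\hv$. On each of the $k+1$ blocks, choose the member that \eqref{eq:inv} provides for the restriction of $X'_\lt$. The union $X''$ dominates $X'$, and
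\begin{align*}
c(X'')&\le(1+\eta)\,c(X_\hv)+\rho^{a-1}\big(\Phi(X'_\lt)+(k+1)\Delta\omega_a\big)\\
&\le\theta\rho^{a-1}\big(c(X_\hv)+\Phi(X_\lt)+(2A+\Delta)k\omega_a+\Delta\omega_a\big).
\end{align*}
The lemma follows, because $\Phi(X)=c(X_\hv)+\Phi(X_\lt)+\Lambda k\omega_a$ and $\Lambda\ge2A+\Delta+1$.
\end{proof}

For a nonempty block $B$, let $\cF^0(B)$ be the result of pruning the union of the families $\cC_a(B,H)$ over all canonical pairs $(H,U)$. To form $\cF^{\ell+1}(B)$, consider all ways to split $B$ into two nonempty blocks $B'$ and $B''$, and all unions of a member of $\cF^\ell(B')$ with a member of $\cF^\ell(B'')$. Prune the family of all these unions, and add the result to $\cF^\ell(B)$. Finally put $\cF_a(B)=\cF^d(B)$. It has at most $(d+1)g^{2K}\le g^{2K+1}$ members.

\begin{lemma}\label{lem:many}
The family $\cF_a(B)$ satisfies \eqref{eq:inv}.
\end{lemma}
\begin{proof}
Let $X$ be an $a$-solution on $B$ with $k$ heavy items. Give \emph{mass} $1$ to each heavy item of $X$, mass $\eta w_j/\omega_a<1$ to each light item $j$ of $X$, and mass $0$ to unused items. Scan $B$ from left to right, and close a piece as soon as its mass reaches $M$. This splits $B$ into nonempty blocks $B_1,\dots,B_s$ of mass at most $M+1$ each. We have $s\le n$ and $s\le1+(k+\eta\,w(X)/\omega_a)/M$. Since $M=\Delta R$, the second bound gives
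\begin{equation}\label{eq:pieces}
s\Delta\omega_{a+1}\le\Delta\omega_{a+1}+k\omega_a+\eta\,w(X).
\end{equation}

Let $X^t$ be the restriction of $X$ to $B_t$, and let $k_t$ be its number of heavy items. As $\eta\le1/R$, every used item has weight at most $\omega_a/\eta$ times its mass. Hence $\eta\,w(X^t)\le(M+1)\omega_a$. Apply Lemma~\ref{lem:round} to $X^t$, and let $(H,U)$ be the canonical pair. The rounded solution has at least $k_t$ heavy items, and at most
\[
(M+1)+2K(M+1)+2K\le M'.
\]
So Lemma~\ref{lem:few} applies to it. The resulting member of $\cC_a(B_t,H)$ has need at most $H\le\need(X^t)$ and gain at least $\gain(X^t)$, so it dominates $X^t$. By \eqref{eq:plus} and $\Delta\omega_a\le\omega_{a+1}$, it costs at most
\[
\theta\rho^{a-1}\big(\theta\,\Phi(X^t)-k_t\omega_a+5A\omega_{a+1}\big).
\]

Now combine the pieces along a binary tree with $s$ leaves and depth at most $d$. The algorithm prunes once at each of the $2s-1$ nodes. Each pruning preserves domination, multiplies the cost by at most $\theta$, and adds at most $4A\omega_{a+1}$. So $\cF^d(B)$ has a member that dominates $X$ and costs at most
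\begin{align*}
\theta^{d+2}\rho^{a-1}\big(\theta\,\Phi(X)-k\omega_a+13As\,\omega_{a+1}\big)
&\le\theta^{d+2}\rho^{a-1}\big((\theta+\eta)\Phi(X)+\Delta\omega_{a+1}\big)\\
&\le\rho^a\big(\Phi(X)+\Delta\omega_{a+1}\big).
\end{align*}
The first inequality uses $\Delta=13A$ and \eqref{eq:pieces}. The second uses $\theta+\eta\le\theta^2$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:stair}}]
We output the cheapest feasible solution in the families $\cF_a([n])$ and $\cC_a([n],0)$, over all $a\le a^*$ and all offsets. If $X^*$ is empty, then $\cF_0([n])$ contains it. Otherwise let $a$ be the highest band that $X^*$ uses, and let $k\ge1$ be its number of items in this band.

If $k\le M'$, then $\cC_a([n],0)$ has a feasible member of cost at most $\rho^a(\Phi(X^*)+\Delta\omega_a)$. If $k>M'$, then $\cF_a([n])$ has a feasible member of cost at most $\rho^a(\Phi(X^*)+M\omega_a)$. In both cases the additive term is at most $\Lambda k\omega_a$. By \eqref{eq:offset}, the output costs at most
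\[
\rho^{a^*}\Big(c(X^*)+2\Lambda\sum_{j\text{ used by }X^*}\omega(j)\Big)\le(1+\eps)^2c(X^*).
\]
Together with the loss from introducing weights, the ratio is $1+O(\eps)$, and we rescale $\eps$.

There are $O_{K,\eps}(1)$ offsets, $O(\log Z)$ bands, and $O(n^2)$ blocks. For each combination, the algorithm examines $n$ times a small number of solutions and guesses, and spends time $O_{K,\eps}((N'+Z)^{O(1)})$ on each. Small numbers are $O_{K,\eps}(nZ)$, so the running time is as claimed.
\end{proof}

This completes the proofs of Theorems~\ref{thm:general} and~\ref{thm:final}.

\section{Hardness for General Cost Functions}\label{sec:hard}

We prove Theorem~\ref{thm:hard} by a reduction from vertex cover in cubic graphs, which is APX-hard \cite{AK00}. Take a cubic graph with edges $1,\dots,m$, and let $\tau$ be the size of its smallest vertex cover. Then $m\le3\tau$. Put $\delta_e=3^{m-e}$, so that
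\begin{equation}\label{eq:geom}
2\sum_{e'>e}\delta_{e'}<\delta_e .
\end{equation}

\paragraph{The tree} Start with a path $H_1,\dots,H_{m+1}$ in which $H_{e+1}$ is the parent of $H_e$. For each vertex $v$, with incident edges $e_1<e_2<e_3$, hang a path $I_{v,e_1},I_{v,e_2},I_{v,e_3}$ from $H_1$, with $I_{v,e_1}$ on top. These are the inner nodes. Their \emph{demands} are $D(H_e)=D(I_{v,e})=\delta_e$ and $D(H_{m+1})=0$. There are two kinds of leaves, and each leaf has a size and a \emph{target}.
\begin{itemize}
\item The leaf $(v,e)$ is a child of $I_{v,e}$. It has size $\delta_e$ and target $H_{e+1}$.
\item The leaf $v$ is a child of $I_{v,e_3}$. It has size $\delta_1$ and target $H_1$.
\end{itemize}
Let $Q$ be one more than the sum of all demands and all leaf sizes. Following a depth-first traversal, assign a time interval to every node, so that the intervals are nested as in the tree and their endpoints are distinct multiples of $Q$. We identify each node with its interval.

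\paragraph{The jobs} Every node has one job, which is released at the start of the node and costs $0$ if it completes by the end of the node. The job of a leaf has the size given above. If it is late, it costs $1$ up to the end of its target, and $\infty$ afterwards. The job of an inner node $I$ costs $\infty$ if it is late. Its size is chosen so that the jobs in the subtree of $I$ have total size $|I|+D(I)$. This size is positive, because the children of $I$ leave a length of at least $Q$ uncovered. All numbers have $O(m)$ bits.

For a set $X$ of leaves, give each job of $X$ the end of its target as deadline, and give every other job the end of its own node. Call $X$ \emph{valid} if these deadlines can be met. The optimum of the instance is the smallest size of a valid set.

\begin{lemma}\label{lem:valid}
A set $X$ is valid if and only if, for every edge $e=\{u,v\}$, it intersects each of
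\[
\{(u,e),(v,e)\},\qquad\{u,(u,e)\},\qquad\{v,(v,e)\}.
\]
\end{lemma}
\begin{proof}
We check the condition of Theorem~\ref{thm:edf} for the intervals $[s,t]$ in which $s$ is a release time and $t>s$ is a deadline. Suppose first that $[s,t]$ is not a node. As the endpoints of nodes are distinct multiples of $Q$, the maximal nodes inside $[s,t]$ have total length at most $t-s-Q$. The size of the jobs in their subtrees exceeds this length by less than $Q$, so the condition holds. It also holds when $[s,t]$ is a leaf.

For an inner node $I$, consider the leaves of $X$ that lie below $I$ and whose target is a strict ancestor of $I$. The condition says that they have total size at least $D(I)$. This is trivial for $H_{m+1}$.

For $H_e$, the leaves that can contribute are the $(x,e')$ with $e'\ge e$. By \eqref{eq:geom}, they supply $\delta_e$ exactly when $X$ contains $(u,e)$ or $(v,e)$. For $I_{v,e}$, the leaves that can contribute are $v$ and the $(v,e')$ with $e'\ge e$. Again by \eqref{eq:geom}, they supply $\delta_e$ exactly when $X$ contains $v$ or $(v,e)$.
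\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:hard}}]
Given a vertex cover, take the leaves $v$ of its vertices. For each edge $e=\{u,v\}$, named so that $v$ is in the cover, add the leaf $(u,e)$. By Lemma~\ref{lem:valid} this set is valid. So the optimum is at most $m+\tau$.

Conversely, let $X$ be valid. Take the vertices $v\in X$, and add one endpoint of each edge $e$ for which both leaves $(\cdot,e)$ are in $X$. By Lemma~\ref{lem:valid} this is a vertex cover, and it has size at most $|X|-m$. A $(1+\alpha)$-approximation for GSP therefore gives a vertex cover of size at most $(1+\alpha)(m+\tau)-m\le(1+4\alpha)\tau$.
\end{proof}

\end{document}
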